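\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Span}{Span}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Many $p$-adic zeta values in every arithmetic progression are linearly independent}
\author{Claude}
\date{Autonomous unpublished manuscript}
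\maketitle

\begin{abstract}
Fix a prime $p$ and an arithmetic progression of odd integers. We show that the $p$-adic zeta values $\zeta_p(k)$, with $k\le s$ in the progression, span a $\Q$-vector space of dimension at least $c\sqrt{s/\log s}$ for all large $s$. For infinitely many $s$ the dimension is at least $s^{\gamma}$, with an explicit $\gamma>1/2$. The same bounds hold for the values of any single non-zero Kubota--Leopoldt $p$-adic $L$-function. Hence the integers $k\ge 2$ at which such a function is irrational are dense in $\Z_p$. We isolate the progression by differentiating a function of several variables in an irrational direction. The non-vanishing of the resulting determinants follows from two zero estimates, proved by reduction modulo an auxiliary prime.
\end{abstract}

\section{Introduction}

The values of the Riemann zeta function at the odd integers $k\ge 3$ have long resisted the methods of transcendence theory. Ap\'ery \cite{Ap79} showed that $\zeta(3)$ is irrational. Rivoal \cite{Riv00} and Ball--Rivoal \cite{BR01} showed that $\zeta(3),\zeta(5),\dots,\zeta(s)$ span a space of dimension $\gg\log s$ over $\Q$. The elimination technique of Fischler--Sprang--Zudilin \cite{FSZ19}, refined by Lai--Yu \cite{LY20}, produced $\gg\sqrt{s/\log s}$ irrational numbers in this list. Fischler reached the same order of magnitude for the dimension:
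\begin{theorem*}[Fischler, \cite{Fis21}]
If $s$ is odd and large enough, then $1,\zeta(3),\zeta(5),\dots,\zeta(s)$ span a $\Q$-vector space of dimension at least $0.21\sqrt{s/\log s}$.
\end{theorem*}
The real case moved quickly in 2026. Fauzan posted a determinantal proof that $\zeta(5)$ is irrational. Fischler--Lai--Sprang--Zudilin \cite{FLSZ26} used this method to gain a factor $\sqrt{\log\log s}$ in the number of irrational values. OpenAI has announced a theory implying the algebraic independence of the real odd zeta values, see the account in \cite{ATG26}. We do not know of a $p$-adic counterpart of that announcement, and nothing below depends on it.

Now let $p$ be a prime. Put $q_p=p$ for odd $p$ and $q_2=4$, and let $\omega$ be the Teichm\"uller character modulo $q_p$. The Kubota--Leopoldt function $L_p(\,\cdot\,,\chi)$ of a Dirichlet character $\chi$ is non-zero exactly when $\chi$ is even. The $p$-adic zeta values are
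\[
\zeta_p(k):=L_p(k,\omega^{1-k}),\qquad k\ge 2,
\]
so they vanish for even $k$. Calegari \cite{Cal05} proved that $\zeta_2(3)$ and $\zeta_3(3)$ are irrational. The irrationality of $\zeta_2(5)$ is due to Calegari--Dimitrov--Tang \cite{CDT25}, with another proof by Lai--Sprang--Zudilin \cite{LSZ25}. For a general prime the basic results are the following.
\begin{theorem*}[Sprang, \cite{Spr20}]
As $s\to\infty$, the numbers $1,\zeta_p(3),\zeta_p(5),\dots,\zeta_p(s)$ span a $\Q$-vector space of dimension at least $\frac{1-o(1)}{2+2\log 2}\log s$.
\end{theorem*}
\begin{theorem*}[Lai--Sprang, \cite{LS23}]
There is an explicit $c_p>0$ such that the list $\zeta_p(3),\zeta_p(5),\dots,\zeta_p(s)$ contains at least $(c_p-o(1))\sqrt{s/\log s}$ irrational numbers as $s\to\infty$.
\end{theorem*}
Lai \cite{Lai24} improved the constant in the first theorem. Lai--Lupu--Sprang \cite{LLS25} bounded the least $k$ with $\zeta_p(k)\notin\Q$ in terms of $p$. Kawashima--Po\"els \cite{KP26} proved linear independence of $p$-adic Hurwitz zeta values at points of large $p$-adic norm.

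These results do not say in which residue classes the irrational values occur. This matters more here than in the real case. The numbers $\zeta_p(k)$ are values of different analytic functions, one for each odd class of $k$ modulo $\varphi(q_p)$. Moreover, $p$-adic discs correspond to residue classes modulo powers of $p$. To our knowledge, for a general prime $p$ it has not been shown that a prescribed function $L_p(\,\cdot\,,\chi)$ is irrational at even one integer $k\ge2$. We prove that every residue class contains many linearly independent values.

\begin{theorem}\label{thmA}
Let $p$ be a prime, $q$ an even positive integer and $k_0$ an odd integer. Put
\[
\delta(s):=\dim_{\Q}\Span_{\Q}\{\zeta_p(k)\mid 2\le k\le s,\ k\equiv k_0 \bmod q\}.
\]
\begin{enumerate}
\item[(1)] There is $c>0$ such that $\delta(s)\ge c\sqrt{s/\log s}$ for all sufficiently large $s$.
\item[(2)] Let
\[
\gamma<\frac{\varphi(q)+1}{2\varphi(q)+1}=\frac12+\frac{1}{4\varphi(q)+2}.
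\]
For every sufficiently large $s_1$ there is an integer $s\in[\sqrt{s_1},s_1]$ with $\delta(s)\ge s^{\gamma}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thmB}
Let $p$ be a prime, $\chi$ an even Dirichlet character, $q$ a positive multiple of $\varphi(q_p)$ and $k_0$ any integer. Then both parts of Theorem \ref{thmA} hold with $L_p(k,\chi)$ in place of $\zeta_p(k)$.
\end{theorem}

A number field has finite dimension over $\Q$. Taking $q=\varphi(q_p)p^e$ for all $e$ therefore gives:

\begin{corollary}
Let $\chi$ be an even Dirichlet character and $E\subset\mathbb{C}_p$ a number field. The integers $k\ge 2$ with $L_p(k,\chi)\notin E$ are dense in $\Z_p$.
\end{corollary}

\begin{remark}
Up to the constant, part (1) of Theorem \ref{thmA} turns the theorem of Lai--Sprang into a linear independence statement inside each progression. Part (2) goes beyond the exponent $1/2$, but only for a sequence of values of $s$. For instance, it gives every exponent below $3/5$ for $\zeta_p(5),\zeta_p(9),\zeta_p(13),\dots$. We do not prove the irrationality of any specified value, nor of a positive proportion of the values.
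\end{remark}

Here is the idea. Up to rational factors, the zeta values are the Taylor coefficients of a function $f$ for which $f(Z+M)-f(Z)$ is a rational function, with $M$ a suitable integer. A progression is cut out by averaging $f(\zeta Z)$ over roots of unity $\zeta$, but the average satisfies no such difference equation. We therefore work on the lattice $\Z[\zeta]\simeq\Z^r$. We replace the arguments $\zeta Z$ by linear forms with integer coefficients in $r$ variables, and we differentiate in one irrational direction, on which these forms are proportional to the roots of unity. At each lattice point the derivatives then involve only the wanted zeta values. Each summand still depends on a single linear form, so a large matrix of derivatives is $p$-adically close to a matrix of small rank.

It remains to show that this matrix has full rank when the zeta values are replaced by approximations. For this we need zero estimates in $r$ variables which are linear in the number of functions, whereas a direct use of B\'ezout's theorem, as in \cite{Phi86}, loses an $r$-th power. We reduce modulo a prime $\ell$ comparable to the degrees. The irrational direction then becomes a line over $\F_\ell$ through many lattice points, and the problem becomes one-dimensional.

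Several ingredients are borrowed. Controlling denominators by a polynomial that vanishes at many integers, while taking about $s$ derivatives, comes from Fischler \cite{Fis21}. Dilations of the argument underlie the elimination technique \cite{FSZ19}. Lai--Sprang \cite{LS23} also obtain non-vanishing from a growing auxiliary prime, by a different mechanism. Our determinants are interpolation determinants in the sense of Laurent \cite{Lau91}. Expansions in many variables along one distinguished curve also appear in \cite{Ope26}, and dimension bounds are deduced from simultaneous approximation in \cite{Li26}. The first steps of our zero estimates imitate Shidlovskii's lemma \cite{Shi89}.

\bigskip

The paper is organized as follows. Section \ref{sec:prelim} reduces both theorems to a more general one and collects facts on simultaneous approximation. Sections \ref{sec:rational} and \ref{sec:forms} introduce the functions and the matrix of linear forms. Its denominators, its $p$-adic behaviour and its size are treated in sections \ref{sec:arith}, \ref{sec:padic} and \ref{sec:arch}. The zero estimates occupy section \ref{sec:zero}, and section \ref{sec:main} finishes the proof.

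\section{Preliminaries}\label{sec:prelim}

We regard $\overline{\Q}$ as a subfield of $\mathbb{C}_p$. For a vector $y$ of algebraic numbers, $\|y\|$ is the largest complex absolute value of a conjugate of one of its entries. On $\mathbb{R}^r$ we use the maximum norm $|\cdot|$. We write $d_m=\operatorname{lcm}(1,\dots,m)$, with $d_0=1$. Chebyshev's estimate gives $\log d_m=O(m)$.

\subsection{$p$-adic $L$-values of periodic functions}

Let $F(t)=\sum_m F_mt^m$ have radius of convergence greater than $1$. Its Volkenborn integral is $\int_{\Z_p}F(t)\,\dd t=\sum_mF_mB_m$, where the $B_m$ are the Bernoulli numbers. It has norm at most $p\max_m|F_m|_p$, and
\begin{equation}\label{eq:volk}
\int_{\Z_p}F(t+1)\,\dd t=\int_{\Z_p}F(t)\,\dd t+F'(0),\qquad \int_{\Z_p}F(-1-t)\,\dd t=\int_{\Z_p}F(t)\,\dd t,
\end{equation}
see \cite[Ch.~5, \S5]{Rob00}.

\begin{definition}
Fix a positive multiple $M$ of $q_p$. A function $\phi\colon\Z\to\overline{\Q}$ is \emph{admissible} if it has period $M$ and vanishes on $p\Z$. For such $\phi$ and $k\ge2$ put
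\[
L(k,\phi):=\frac{1}{(k-1)M}\sum_{\substack{0<u\le M\\ p\nmid u}}\phi(u)\int_{\Z_p}(u+Mt)^{1-k}\,\dd t,
\]
and let
\[
f_\phi(Z):=\sum_{k\ge2}(-1)^k(k-1)L(k,\phi)Z^{k-2}.
\]
\end{definition}

If the conductor of $\chi$ divides $M$, then \cite[Theorem 5.11]{Was97} says that
\begin{equation}\label{eq:KL}
L_p(k,\chi)=L(k,\chi\omega^{k-1}),
\end{equation}
where $\chi\omega^{k-1}$ is given the value $0$ on $p\Z$. In particular $\zeta_p(k)=L(k,\phi)$ when $\phi$ is the indicator function of $\Z\setminus p\Z$.

\begin{lemma}\label{lem:f}
Let $\phi$ be admissible.
\begin{enumerate}
\item[(1)] If $\phi(-u)=(-1)^k\phi(u)$ for all $u$, then $L(k,\phi)=0$.
\item[(2)] The coefficients of $f_\phi$ have norm at most $\max_u|\phi(u)/(pM)|_p$. For $|Z|_p<1$,
\[
f_\phi(Z+M)=f_\phi(Z)-\sum_{0<u\le M}\frac{\phi(u)}{(Z+u)^2}.
\]
\end{enumerate}
\end{lemma}

Here and below, terms with $p\mid u$ are omitted.

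\begin{proof}
For (1), substitute $t\mapsto-1-t$ and $u\mapsto M-u$. This changes $u+Mt$ into its negative, so \eqref{eq:volk} gives $L(k,\phi)=-L(k,\phi)$. The bound in (2) holds because $(u+Mt)^{1-k}\in\Z_p[[Mt]]$. Summing the geometric series, we find
\[
f_\phi(Z)=\frac1M\sum_{0<u\le M}\phi(u)\int_{\Z_p}\frac{\dd t}{Z+u+Mt},
\]
and the difference equation follows from \eqref{eq:volk}.
\end{proof}

We shall prove the following statement.

\begin{theorem}\label{thmC}
Let $c_1,\dots,c_T$ be non-zero algebraic numbers with $c_\mu/c_\nu\notin\Q$ for $\mu\ne\nu$. Let $K=\Q(c_1,\dots,c_T)$ and $r=[K:\Q]$. Let $\phi_1,\dots,\phi_T$ be admissible with $\phi_1\neq0$, and put
\[
\Lambda(k):=\sum_{\mu=1}^Tc_\mu^k\,L(k,\phi_\mu).
\]
For a number field $E$ containing $K$ and the values of the $\phi_\mu$, let
\[
\delta_E(s):=\dim_E\Span_E\{1,\Lambda(2),\dots,\Lambda(s)\}.
\]
\begin{enumerate}
\item[(1)] There is $c>0$, independent of $E$, such that $\delta_E(s)\ge c\sqrt{s/([E:\Q]\log s)}$ for all $s\ge2$.
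\item[(2)] If $\gamma<\frac{r+1}{2r+1}$, then for every sufficiently large $s_1$ there is an integer $s\in[\sqrt{s_1},s_1]$ with $\delta_E(s)>s^\gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}[Deduction of Theorems \ref{thmA} and \ref{thmB}]
By \eqref{eq:KL}, in both theorems the values in question are $L(k,\phi)$ for $k\equiv k_0\bmod q$. Here $q$ is even, and $\phi\ne0$ is a fixed admissible function with $\phi(-u)=(-1)^{k_0-1}\phi(u)$. Let $\zeta$ be a primitive $q$-th root of unity, and take
\[
T=q/2,\qquad c_\mu=\zeta^{\mu},\qquad \phi_\mu=\zeta^{-\mu k_0}\phi\qquad(1\le\mu\le T).
\]
For $\mu\ne\nu$ the quotient $c_\mu/c_\nu$ is a root of unity other than $\pm1$, and $r=\varphi(q)$. We have $\Lambda(k)=L(k,\phi)\sum_\mu\zeta^{\mu(k-k_0)}$. If $k-k_0$ is odd, the first factor vanishes by Lemma \ref{lem:f}. If $k-k_0$ is even, the second factor is $T$ for $k\equiv k_0\bmod q$ and $0$ otherwise. Thus $\delta(s)\ge\delta_E(s)-1$. Now apply Theorem \ref{thmC} with a fixed $E$, using a slightly larger $\gamma$ in part (2).
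\end{proof}

From now on we are in the situation of Theorem \ref{thmC}. Multiplying all $c_\mu$, or all $\phi_\mu$, by a positive integer does not change $\delta_E$. So we may assume that $c_\mu\in M\cO_K$ and that $\phi_\mu/(pM)$ takes algebraic integer values. Let $D=[E:\Q]$, let $E_p$ be the closure of $E$ in $\mathbb{C}_p$, and let $\cO_p$ be its ring of integers. By Lemma \ref{lem:f} the series $f_{\phi_\mu}$ have coefficients in $\cO_p$, and the numbers
\[
\xi_1:=1,\qquad \xi_k:=(-1)^k(k-1)\Lambda(k)\quad(k\ge2)
\]
lie in $\cO_p$. The letters $C,C_1,C_2,\dots$ denote positive constants depending only on $p$, $M$ and the $c_\mu$. The value of $C$ may change from line to line.

\subsection{Simultaneous approximation}

Let $V_s\subset E^s$ be the subspace defined by all the $E$-linear equations that $(\xi_1,\dots,\xi_s)$ satisfies. It has dimension $\delta_E(s)$. For $u\le s$, truncation to the first $u$ coordinates maps $V_s$ into $V_u$.

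\begin{definition}
For a positive integer $\Omega$ put $X:=p^{[E_p:\Q_p]\Omega/D}$. For $\tau>0$ let
\[
\cY_s(\tau):=\bigl\{y\in V_s\cap\cO_E^s\ \big|\ \|y\|\le X^{1-\tau}\text{ and } y_k-y_1\xi_k\in p^\Omega\cO_p\text{ for all }k\le s\bigr\}.
\]
\end{definition}

This is a finite set, depending on $\Omega$. For $m\in\Z$, the norm to $\Q$ of a non-zero element $\Delta\in\cO_E\cap p^{m\Omega}\cO_p$ is at least $X^{mD}$ in absolute value. Hence
\begin{equation}\label{eq:liouville}
0\ne\Delta\in\cO_E\cap p^{m\Omega}\cO_p\quad\Longrightarrow\quad\|\Delta\|\ge X^m.
\end{equation}

\begin{lemma}\label{lem:approx}
Fix $s$ and $\tau>0$. The following hold for all sufficiently large $\Omega$.
\begin{enumerate}
\item[(1)] The map $y\mapsto y_1$ is injective on $\cY_s(\tau)$.
\item[(2)] If $\tau<1$, then $\#\cY_s(\tau)\gg X^{D(1-\tau\delta_E(s))}$, with an implied constant independent of $\Omega$.
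\item[(3)] Let $u\le s$ and $\tau'>0$. If the truncations of the elements of $\cY_s(\tau)$ to $E^u$ span a space of dimension $m$, then
\[
\#\cY_s(\tau)\le(5X^{\tau'})^{Dm}\,\#\cY_u(\tau').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $y_1=y_1'$, the entries of $y-y'$ lie in $p^\Omega\cO_p$. Since $\|y-y'\|\le2X^{1-\tau}<X$, they vanish by \eqref{eq:liouville}.

(2) There are $\gg X^{D(1-\tau)\delta_E(s)}$ points $y\in V_s\cap\cO_E^s$ with $\|y\|\le X^{1-\tau}/2$. The vectors $y-y_1(\xi_1,\dots,\xi_s)$ are integral points of $V_s\otimes E_p$ with first coordinate $0$. Such points form a free $\cO_p$-module of rank $\delta_E(s)-1$, which has $X^{D(\delta_E(s)-1)}$ classes modulo $p^\Omega$. Take the most popular class and subtract one of its members $y$ from all the others.

(3) By (1), the truncations are distinct. They lie in a ball of radius $X$ in a real normed space of dimension $Dm$. Such a ball is covered by at most $(5X^{\tau'})^{Dm}$ sets of diameter at most $X^{1-\tau'}$. The difference of two truncations in the same set belongs to $\cY_u(\tau')$.
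\end{proof}

\section{Rational functions}\label{sec:rational}

In this section we build a function of $r$ variables whose derivatives in one direction involve only the numbers $\Lambda(k)$.

Fix a $\Z$-basis $w_1=1,w_2,\dots,w_r$ of $\cO_K$. Put $w=(w_1,\dots,w_r)$, $x=(x_1,\dots,x_r)$ and
\[
\partial:=w_1\frac{\partial}{\partial x_1}+\dots+w_r\frac{\partial}{\partial x_r}.
\]
Thus $\partial$ acts as $\dd/\dd z$ on every line $x=j+zw$. Let $\sigma_\mu$ be the linear form in $x$ with rational coefficients such that $\sigma_\mu(w)=c_\mu$. Its coefficients lie in $M\Z$. No two of the $\sigma_\mu$ are proportional, since $c_\mu/c_\nu\notin\Q$. Fix a positive integer $\lambda_0$ with $|\sigma_\mu(x)|\le\lambda_0|x|$ for all $\mu$ and all real $x$.

We use the convention $\sum_{0<u\le U}:=-\sum_{U<u\le0}$ for $U<0$.

\begin{definition}
For $x$ in the closed unit polydisc of $\mathbb{C}_p^r$ and for $\alpha\in\Z^r$, put
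\[
g(x):=\sum_{\mu=1}^Tc_\mu^2f_{\phi_\mu}(\sigma_\mu(x)),\qquad
H_\alpha(x):=\sum_{\mu=1}^Tc_\mu^2\sum_{0<u\le\sigma_\mu(\alpha)}\frac{\phi_\mu(u)}{(\sigma_\mu(x)+u)^2}.
\]
\end{definition}

The rational function $H_\alpha\in E(x)$ has no pole on $\Z^r$, because $p$ divides $\sigma_\mu(x)$ there and does not divide $u$.

\begin{lemma}\label{lem:g}
For $j,\alpha\in\Z^r$ we have
\begin{equation}\label{eq:cocycle}
H_{j+\alpha}(x)=H_j(x)+H_\alpha(x+j),
\end{equation}
and
\[
g(j+zw)=\sum_{k\ge2}\xi_kz^{k-2}-H_j(zw).
\]
\end{lemma}

\begin{proof}
The first identity holds because $\sigma_\mu(j)$ is a period of $\phi_\mu$. Iterating the difference equation of Lemma \ref{lem:f} gives $g(x+j)=g(x)-H_j(x)$. Finally $g(zw)=\sum_\mu c_\mu^2f_{\phi_\mu}(c_\mu z)=\sum_{k\ge 2}\xi_kz^{k-2}$.
\end{proof}

We shall replace the $\xi_k$ by approximations. For $y\in E_p^s$ and $j\in\Z^r$, define
\[
g_j^y(z):=\sum_{k=2}^sy_kz^{k-2}-y_1H_j(zw)\in E_p[[z]].
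\]
This series is linear in $y$.

\section{Linear forms}\label{sec:forms}

We now define a matrix of linear forms in $y$. Let $s\ge3$, and let $a,b,B$ be positive integers with
\[
a+b\le s,\qquad B\le s.
\]
Let $n$ be a further positive integer. The phrase ``for large $n$'' allows the threshold to depend on $s,a,b,B$ and on the data of Theorem \ref{thmC}, including $E$, but on nothing else. Put
\[
n':=\lambda_0Bn,\qquad N:=(r+6T\lambda_0)Bn.
\]
For $1\le h\le B$ and $\beta\in\{0,\dots,Bn-1\}^r$, let
\[
F_{h,\beta}(x):=\prod_{\nu=1}^r\binom{x_\nu}{\beta_\nu}\cdot\prod_{\mu=1}^T\binom{h\sigma_\mu(x)+n'}{2n'+1}^{2}.
\]
This polynomial has degree at most $N$ and takes integer values on $\Z^r$. It is divisible by $(h\sigma_\mu(x)+v)^2$ for all $\mu$ and all integers $|v|\le n'$.

\begin{definition}
The matrix $\cL(y)$ has rows indexed by the triples $(h,\beta,i)$, with $h,\beta$ as above and $0\le i<a$. Its columns are indexed by the pairs $(j,e)$ with $j\in\Z^r$, $|j|\le n$ and $0\le e<b$. Its entries are
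\[
\Bigl(\frac{\dd}{\dd z}\Bigr)^{i+e}\Bigl(F_{h,\beta}(j+zw)\,g^y_{hj}(hz)\Bigr)\Big|_{z=0}.
\]
The number of rows is $R:=aB(Bn)^r$.
\end{definition}

Write $m=i+e$, so that $m\le s-2$. In the entry above, the coefficient of $y_1$ is
\begin{equation}\label{eq:coef1}
-\partial^m\bigl(F_{h,\beta}(x)H_{hj}(hx-hj)\bigr)\big|_{x=j}.
\end{equation}
The coefficient of $y_k$ for $2\le k\le m+2$ is
\begin{equation}\label{eq:coefk}
\frac{m!\,h^{k-2}}{(m-k+2)!}\,(\partial^{m-k+2}F_{h,\beta})(j).
\end{equation}
The remaining coefficients vanish.

\begin{definition}\label{def:ann}
An \emph{annihilator} of a set $\cY\subset E^s$ is a family of polynomials $P_{h,i}\in E[x]$ $(1\le h\le B,\ 0\le i<a)$ of degree at most $N$, not all zero, such that
\[
\sum_{h,i}P_{h,i}(j+zw)\Bigl(\frac{\dd}{\dd z}\Bigr)^i\bigl(g^y_{hj}(hz)\bigr)=O(z^b)
\]
for all $y\in\cY$ and all $j\in\Z^r$ with $|j|\le n$.
\end{definition}

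An annihilator of $\cY$ is also an annihilator of its $E$-span.

\begin{lemma}\label{lem:rank}
Let $\cY\subset E^s$ be finite. If $\cY$ has no annihilator, then the matrix obtained by placing the $\cL(y)$, $y\in\cY$, side by side has rank $R$.
\end{lemma}

\begin{proof}
Suppose that the rows satisfy a non-trivial relation with coefficients $t_{h,\beta,i}\in E$. By the Leibniz rule we can write
\[
\sum_{\beta,i}t_{h,\beta,i}\,\partial^i\circ F_{h,\beta}=\sum_iP_{h,i}(x)\,\partial^i,\qquad\deg P_{h,i}\le N.
\]
The relation says exactly that the $P_{h,i}$ satisfy the condition of Definition \ref{def:ann}. Take $h$ and $i$ such that some $t_{h,\beta,i}$ is non-zero, with $i$ maximal. Then $P_{h,i}=\sum_\beta t_{h,\beta,i}F_{h,\beta}\ne0$. So $\cY$ has an annihilator.
\end{proof}

\section{Arithmetic properties}\label{sec:arith}

The purpose of this section is to show that
\[
\fd:=d_{2n'+1}^{\,2}\prod_{i=1}^sd_{\lfloor N/i\rfloor}
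\]
is a common denominator of our linear forms. The second factor plays the same role as in \cite{Fis21}.

\begin{lemma}\label{lem:jets}
Let $F\in\Q[x]$ have degree at most $N$ and take integer values on $\Z^r$. Let $0\le m\le s$ and $j\in\Z^r$. Then
\[
\Bigl(\prod_{i=1}^sd_{\lfloor N/i\rfloor}\Bigr)(\partial^mF)(j)\in\cO_K,\qquad
\|(\partial^mF)(j)\|\le(rN)^m2^N\max_{\substack{x\in\Z^r\\|x-j|\le N}}|F(x)|.
\]
\end{lemma}

\begin{proof}
Let $\nabla_\nu$ be the forward difference in $x_\nu$. On polynomials we have $\partial=\sum_\nu w_\nu\log(1+\nabla_\nu)$. So $(\partial^mF)(j)$ is a sum of at most $(rN)^m$ terms
\[
\pm\frac{w_{\nu_1}\cdots w_{\nu_m}}{u_1\cdots u_m}\,(\nabla_{\nu_1}^{u_1}\cdots\nabla_{\nu_m}^{u_m}F)(j),\qquad u_i\ge1,\quad u_1+\dots+u_m\le N.
\]
The iterated differences are integers. The $i$-th largest of $u_1,\dots,u_m$ is at most $N/i$, which gives the first assertion.

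For the second assertion, each iterated difference is at most $2^N$ times the stated maximum. Under any complex embedding, the absolute values of the remaining factors add up to at most $(r\|w\|\sum_{u\le N}1/u)^m$. This is at most $(rN)^m$ once $N\ge\|w\|(1+\log N)$. We assume from now on that $n$ is large enough for this to hold, and the lemma is understood under this assumption.
\end{proof}

\begin{lemma}\label{lem:integral}
The entries of $\fd\,\cL(y)$ are linear forms in $y$ with coefficients in $\cO_E$.
\end{lemma}

\begin{proof}
For \eqref{eq:coefk} this is Lemma \ref{lem:jets}. In \eqref{eq:coef1}, the denominators of $H_{hj}(hx-hj)$ are $(h\sigma_\mu(x)+v)^2$ with $v=u-h\sigma_\mu(j)$, and $|v|\le h|\sigma_\mu(j)|\le n'$. Hence $d_{2n'+1}^2F_{h,\beta}(x)H_{hj}(hx-hj)$ is a sum of at most $Tn'$ polynomials
\begin{equation}\label{eq:quotient}
\frac{d_{2n'+1}^2\,F_{h,\beta}(x)}{(h\sigma_\mu(x)+v)^2},\qquad|v|\le n',
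\end{equation}
with coefficients $\pm c_\mu^2\phi_\mu(u)\in\cO_E$. For $0\le i<m$ we have
\[
\frac{1}{Z-i}\binom{Z}{m}=\binom Zi\binom{Z-i-1}{m-1-i}\int_0^1t^i(1-t)^{m-1-i}\,\dd t,
\]
and the integral lies in $d_m^{-1}\Z$. Taking $m=2n'+1$ shows that the polynomials \eqref{eq:quotient} take integer values on $\Z^r$. Lemma \ref{lem:jets} applies to them.
\end{proof}

\section{$p$-adic norm}\label{sec:padic}

Next we show that the maximal minors built from good approximations are $p$-adically small. This is where we use that each summand of $g$ depends on a single linear form.

\begin{lemma}\label{lem:padic}
Let $\Delta$ be an $R\times R$ minor of the matrix obtained by placing the $\fd\,\cL(y)$, $y\in\cY_s(\tau)$, side by side. Then
\[
\Delta\in\cO_E\cap p^{(R-R_0)\Omega}\cO_p,\qquad\text{where}\quad R_0:=T(N+\Omega+s)(N+1)^{r-1}.
\]
\end{lemma}

\begin{proof}
We have $\Delta\in\cO_E$ by Lemma \ref{lem:integral}. Write $\xi=(\xi_1,\dots,\xi_s)$. Since $i+e\le s-2$, Lemma \ref{lem:g} shows that the entries of $\fd\,\cL(\xi)$ are
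\[
\fd\,\partial^{i+e}\bigl(F_{h,\beta}(x)\,g(hx)\bigr)\big|_{x=j}.
\]
Split each $f_{\phi_\mu}$ into its terms of degree less than $\Omega+s$ and a tail. This gives $\fd\,\cL(\xi)=\cL'+\cL''$. At a point of $p\Z$, the derivatives of order at most $s$ of a tail lie in $p^\Omega\cO_p$. By the Leibniz rule and Lemma \ref{lem:jets}, the entries of $\cL''$ lie in $p^\Omega\cO_p$. Those of $\cL'$ therefore lie in $\cO_p$.

Each row of $\cL'$ has the form $((\partial^eF)(j))_{j,e}$, where $F$ belongs to the span of the polynomials
\[
P(x)\,\sigma_\mu(x)^m\qquad(\deg P\le N,\quad 0\le m<\Omega+s,\quad1\le\mu\le T).
\]
Indeed, this span is stable under $\partial$. For fixed $\mu$, take $\sigma_\mu$ as one of $r$ linear coordinates. The polynomials then have degree less than $N+\Omega+s$ in this coordinate, and at most $N$ in each of the others. So $\cL'$ has rank at most $R_0$.

For $y\in\cY_s(\tau)$, Lemma \ref{lem:integral} gives $\fd\,\cL(y)\equiv y_1\cL'\bmod p^\Omega$. The matrices $y_1\cL'$, placed side by side, still have rank at most $R_0$. Hence $\Delta=\det(U+p^\Omega U')$, where $U$ and $U'$ have entries in $\cO_p$ and $U$ has rank at most $R_0$. Expand the determinant multilinearly in the rows. Every non-zero term takes at least $R-R_0$ rows from $p^\Omega U'$.
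\end{proof}

\section{Archimedean properties}\label{sec:arch}

A crude bound for the size of the coefficients suffices. What matters is that its exponent is only logarithmic in $s$.

\begin{lemma}\label{lem:arch}
For large $n$, every coefficient $t$ of an entry of $\fd\,\cL(y)$ satisfies $\|t\|\le e^{C_1Bn\log s}$.
\end{lemma}

\begin{proof}
Chebyshev's estimate gives $\log\fd\le C(n'+N\sum_{i\le s}1/i)\le CBn\log s$. Let $x\in\Z^r$ with $|x|\le n+N$. Then $|\binom{x_\nu}{\beta_\nu}|\le2^{n+N+Bn}$, and $|h\sigma_\mu(x)+v|\le CBn'$ for $|v|\le n'$. A product of at most $2n'+1$ such linear factors, divided by $(2n'+1)!$, is therefore at most $(CB)^{2n'+1}$. As $B\le s$, the values at $x$ of $F_{h,\beta}$ and of the polynomials \eqref{eq:quotient} are at most $e^{CBn\log s}$ in absolute value. Now apply Lemma \ref{lem:jets} to \eqref{eq:coef1} and \eqref{eq:coefk}. Apart from $2^N$, the remaining factors grow at most polynomially in $n$.
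\end{proof}

\section{Non-vanishing}\label{sec:zero}

In this section we prove two zero estimates which rule out annihilators. Both are obtained on a line in positive characteristic.

\subsection{An auxiliary prime}

We first fix a geometric constant. Let $1\le v\le M$. As the $\sigma_\mu$ are pairwise non-proportional, there is a point of $\mathbb{R}^r$ at which $\sigma_1=v$ and $\sigma_\mu\notin\Z$ for all $\mu\ge2$. Near this point choose two closed cubes $\mathcal{C}_v^-$ and $\mathcal{C}_v^+$, with sides parallel to the axes, such that
\begin{itemize}
\item $\lfloor\sigma_1\rfloor=v-1$ on $\mathcal{C}_v^-$ and $\lfloor\sigma_1\rfloor=v$ on $\mathcal{C}_v^+$;
\item $\lfloor\sigma_\mu\rfloor$ is constant on $\mathcal{C}_v^-\cup\mathcal{C}_v^+$ for each $\mu\ge2$.
\end{itemize}
We may give all these cubes the same side length $\eta\le1$.

For large $n$, the prime ideal theorem provides a prime $\mathfrak{l}$ of $K$ whose norm is a prime number $\ell$ with
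\[
2N/\eta\le\ell\le4N/\eta.
\]
Let $\cO_{\mathfrak{L}}$ be the local ring of $E$ at a prime $\mathfrak{L}$ above $\mathfrak{l}$, and let $\F$ be its residue field. For large $n$ we have $\ell>\max(M,s)$, and the $c_\mu$ and the non-zero values of $\phi_1$ are units of $\cO_{\mathfrak{L}}$. Substituting $x=zw$ and reducing modulo $\mathfrak{L}$ defines a ring homomorphism
\[
\cO_{\mathfrak{L}}[x]\bigl[(\sigma_\mu(x)+u)^{-1}\mid 1\le\mu\le T,\ u\in\Z\bigr]\longrightarrow\F(z),\qquad F\longmapsto F^*.
\]
It turns $\partial$ into $\dd/\dd z$. Consider the lattice
\[
\Gamma:=\{\theta\in\Z^r\mid\theta\equiv\theta_1w\bmod\mathfrak{l}\},
\]
which has index $\ell^{r-1}$ in $\Z^r$. For $\theta\in\Gamma$ we have $F(x+\theta)^*=F^*(z+\theta_1)$.

\begin{lemma}\label{lem:line}
Let $F\in\cO_{\mathfrak{L}}[x]$ with $F^*\ne0$. Suppose that $F(j+zw)$ has order at least $e$ at $z=0$ for all $j\in\Z^r$ with $|j|\le n/2$. Then $e\le C B^{r}\deg F/N$.
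\end{lemma}

\begin{proof}
The cube $[0,n/2]^r$ contains at least $(n/2)^r$ integer points. At least $(n/2)^r\ell^{1-r}$ of them lie in one class modulo $\Gamma$. Subtracting one of these from all of them, we get as many $\theta\in\Gamma$ with $|\theta|\le n/2$. They are distinct modulo $\ell$, so their first coordinates are distinct modulo $\ell$. Each $\theta_1$ is a zero of $F^*$ of order at least $e$. Hence $e(n/2)^r\le\ell^{r-1}\deg F$, and we conclude from $\ell\le CN$ and $N\le CBn$.
\end{proof}

The irrationality of the direction $w$ enters through the next lemma.

\begin{lemma}\label{lem:shift}
Let $v_\alpha\in\F(z)^m$ $(\alpha\in\Z^r)$ be row vectors. Suppose that for each $\theta\in\Gamma$ there is a matrix $U_\theta$ over $\F(z)$ with
\[
v_{\alpha+\theta}(z)=v_\alpha(z+\theta_1)U_\theta(z)\qquad\text{for all }\alpha.
\]
Then the $\F(z)$-span of all the $v_\alpha$ is generated by those with $|\alpha|\le C_2m\,\ell^{1-1/r}$.
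\end{lemma}

\begin{proof}
The dual lattice of $\Gamma$ consists of the vectors $t/\ell$ with $t\in\Z^r$ and $\sum_\nu t_\nu w_\nu\in\mathfrak{l}$. If $t\ne0$, this element of $\mathfrak{l}$ is non-zero, so its norm is at least $\ell$ in absolute value. Thus $|t|\ge\ell^{1/r}/C$. By Mahler's transference theorem \cite[Ch.~VIII]{Cas71}, the first minimum of the dual lattice times the last minimum of $\Gamma$ is bounded in terms of $r$. Hence $\Gamma$ has a basis $\theta^{(1)},\dots,\theta^{(r)}$ of vectors of norm at most $C\ell^{1-1/r}$.

Let $\Sigma_0$ be the set of integer points in the parallelepiped spanned by this basis. It meets every class modulo $\Gamma$. Put $\Sigma_{i+1}=\Sigma_i+\{0,\pm\theta^{(1)},\dots,\pm\theta^{(r)}\}$, and let $W_i$ be the span of the $v_\alpha$ with $\alpha\in\Sigma_i$. Then $W_i=W_{i+1}$ for some $i\le m$. For $\theta=\pm\theta^{(\nu)}$, the map $v(z)\mapsto v(z+\theta_1)U_\theta(z)$ is semilinear and sends the generators of $W_i$ into $W_{i+1}$. So it preserves $W_i$. It follows that $W_i$ contains every $v_\alpha$.
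\end{proof}

We shall use this with $m\le aB+1$. The bound $C_2m\ell^{1-1/r}$ is then $o(n)$.

\begin{lemma}\label{lem:basis}
Let $\mathcal{P}\subset E[x]$ be a space of dimension $\rho$ consisting of polynomials of degree at most $N$. Let $Q_1,\dots,Q_\rho$ be an $\cO_{\mathfrak{L}}$-basis of $\mathcal{P}\cap\cO_{\mathfrak{L}}[x]$. Then the vectors
\[
\bigl(Q_1(x+\alpha)^*,\dots,Q_\rho(x+\alpha)^*\bigr),\qquad\alpha\in\Z^r,
\]
span $\F(z)^\rho$.
\end{lemma}

\begin{proof}
The reductions of the $Q_\nu$ in $\F[x]$ are linearly independent. They have degree less than $\ell$, so they are linearly independent as functions on $\F_\ell^r$. Hence the vectors already have rank $\rho$ at $z=0$.
\end{proof}

\subsection{One vector with non-zero first coordinate}

\begin{proposition}\label{prop:zero1}
Let $B=1$ and let $n$ be large. If some $y\in E^s$ with $y_1\ne0$ has an annihilator, then $b\le C_3a$.
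\end{proposition}

\begin{proof}
We may assume that $y_1=1$. Write $P_i=P_{1,i}$. After scaling, all $P_i$ lie in $\cO_{\mathfrak{L}}[x]$ and one of them is non-zero modulo $\mathfrak{L}$. Apply Lemma \ref{lem:basis} to their span. We get $\rho\le a$ and
\[
\sum_{i<a}P_i(x)\,\partial^i=\sum_{\nu=1}^\rho Q_\nu(x)A_\nu(\partial),
\]
where the $A_\nu$ are polynomials with coefficients in $\cO_{\mathfrak{L}}$. For $\alpha\in\Z^r$ put
\[
S_\alpha(x):=\sum_{i<a}P_i(x+\alpha)\,\partial^iH_\alpha(x),\qquad
\mathbf{v}_\alpha(x):=\bigl(Q_1(x+\alpha),\dots,Q_\rho(x+\alpha),S_\alpha(x)\bigr).
\]
By \eqref{eq:cocycle}, for $\theta\in\Gamma$ we have
\[
S_{\alpha+\theta}(x)=S_\alpha(x+\theta)+\sum_\nu Q_\nu(x+\theta+\alpha)\,A_\nu(\partial)H_\theta(x).
\]
So Lemma \ref{lem:shift} applies to the vectors $\mathbf{v}_\alpha^*\in\F(z)^{\rho+1}$. Their span $W$ is generated by those with $|\alpha|\le n_1$, where $n_1=C_2(a+1)\ell^{1-1/r}=o(n)$.

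\emph{Step 1: $W$ has dimension $\rho+1$.} Suppose not. By Lemma \ref{lem:basis}, $W$ then projects isomorphically onto the first $\rho$ coordinates. So there are $t_1,\dots,t_\rho\in\F(z)$ with
\begin{equation}\label{eq:split}
S_\alpha^*(z)=\sum_\nu t_\nu(z)\,Q_\nu(x+\alpha)^*\qquad\text{for all }\alpha\in\Z^r.
\end{equation}
We compare poles at $z=0$. The principal part of $H_\alpha^*$ is $\psi(\alpha)z^{-2}$, where
\[
\psi(\alpha):=\sum_\mu\ \sum_{0<v\le\sigma_\mu(\alpha/\ell)}\phi_\mu(\ell v)\bmod\mathfrak{L}.
\]
Let $i_0$ be the largest index with $P_{i_0}\not\equiv0\bmod\mathfrak{L}$. Let $P\in\F[x]$ be the reduction of $(-1)^{i_0}(i_0+1)!\,P_{i_0}$, which is non-zero since $\ell>s$. The coefficient of $z^{-i_0-2}$ on the left of \eqref{eq:split} is $\psi(\alpha)P(\alpha)$. On the right it is $Q(\alpha)$, for some $Q\in\F[x]$ of degree at most $N$. Thus
\[
\psi(\alpha)P(\alpha)=Q(\alpha)\qquad\text{for all }\alpha\in\Z^r.
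\]
As $\ell\nmid M$, we can choose $1\le v\le M$ with $\phi_1(\ell v)\ne0$. The function $\psi$ takes a constant value $\psi^{\pm}$ on the integer points of $\ell\,\mathcal{C}_v^{\pm}$, and $\psi^+-\psi^-=\phi_1(\ell v)\ne0$ in $\F$. Since $\eta\ell\ge N+1$, each of these two cubes contains a product of $r$ sets of $N+1$ consecutive integers. A polynomial over $\F$ of degree at most $N$ that vanishes on such a grid is zero. Hence $\psi^+P=Q=\psi^-P$, which contradicts $P\neq0$.

\emph{Step 2: counting zeros.} By Step 1 there are $\alpha_0,\dots,\alpha_\rho$ of norm at most $n_1\le n/2$ such that $\Delta:=\det(\mathbf{v}_{\alpha_0},\dots,\mathbf{v}_{\alpha_\rho})$ satisfies $\Delta^*\ne0$. Let $|j|\le n/2$ and $|\alpha|\le n_1$. By \eqref{eq:cocycle} we have $g^y_{j+\alpha}(z)=g^y_j(z)-H_\alpha(j+zw)$. The condition of Definition \ref{def:ann} at the point $j+\alpha$ therefore reads
\[
S_\alpha(j+zw)=\sum_\nu Q_\nu(j+zw+\alpha)\,A_\nu\Bigl(\frac{\dd}{\dd z}\Bigr)g_j^y(z)+O(z^b).
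\]
So, modulo $z^b$, the last coordinate of $\mathbf{v}_\alpha(j+zw)$ is a combination of the others, with coefficients independent of $\alpha$. It follows that $\Delta(j+zw)=O(z^b)$. Now
\[
F(x):=\Delta(x)\prod_{\mu=1}^T\ \prod_{|u|\le\lambda_0n_1}(\sigma_\mu(x)+u)^{a+1}
\]
lies in $\cO_{\mathfrak{L}}[x]$ and satisfies $F^*\neq0$. Its degree is at most $(a+1)N+o(n)\le3aN$. Lemma \ref{lem:line} gives $b\le C_3a$.
\end{proof}

\subsection{Many vectors with vanishing first coordinate}

For $y\in E^s$ with $y_1=0$, the series $g_j^y(z)=\sum_{k\ge2}y_kz^{k-2}$ does not depend on $j$. We call its order at $z=0$ the \emph{order} of $y$.

\begin{proposition}\label{prop:zero2}
Let $B\le m\le a$ and let $n$ be large. Consider $m$ vectors of $E^s$ with vanishing first coordinate and with distinct orders in $[a,b/2]$. If this set has an annihilator, then $mb\le C_4\,aB^{r+1}$.
\end{proposition}

\begin{proof}
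Let $Y_1,\dots,Y_m$ be the corresponding series, scaled so that $Y_l=z^{o_l}(1+O(z))$. Apply Lemma \ref{lem:basis} to the span of the $P_{h,i}$, and write
\[
(P_{h,i})_{h,i}=\sum_{\nu=1}^\rho Q_\nu A_\nu
\]
with constant families $A_\nu\in E^{B\times a}$. The $A_\nu$ are linearly independent, because the $P_{h,i}$ span a space of dimension $\rho$. We let a constant family $A=(A_{h,i})$ act on series by
\[
AY:=\sum_{h,i}A_{h,i}\Bigl(\frac{\dd}{\dd z}\Bigr)^i\bigl(Y(hz)\bigr).
\]
If $A\ne0$, its \emph{top index} is the largest $i$ that occurs in it. Its \emph{top part} is obtained by setting the entries with smaller $i$ equal to zero.

\emph{Step 1: a minor of small order.} Put $m_0=\lfloor m/B\rfloor$, so that $1\le m_0\le a$. Cut $[0,a)$ into $\lceil a/m_0\rceil\le4aB/m$ intervals of length at most $m_0$. The span of the $A_\nu$ has a basis whose top parts are linearly independent. Among its elements we find $A'_1,\dots,A'_{\rho'}$ whose top indices $i_1,\dots,i_{\rho'}$ lie in one interval $[i_0,i_0+m_0)$, where
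\[
\rho'\ge\frac{\rho m}{4aB}.
\]
We have $A'_\nu Y_l=z^{o_l-i_\nu}(e_\nu(o_l)+O(z))$, with
\[
e_\nu(o):=o(o-1)\cdots(o-i_\nu+1)\sum_{h=1}^B(A'_\nu)_{h,i_\nu}\,h^o.
\]
Divide by the common factor $o(o-1)\cdots(o-i_0+1)$, which is non-zero for $o\ge a$. The $e_\nu$ become linearly independent combinations of the $m_0B\le m$ functions $o^ih^o$ with $0\le i<m_0$ and $1\le h\le B$. By Rolle's theorem, a non-zero real combination of these functions has fewer than $m_0B$ real zeros. So the integer matrix $(o_l^ih^{o_l})$ has rank $m_0B$, and therefore $(e_\nu(o_l))_{\nu,l}$ has rank $\rho'$.

It follows that $(A'_\nu Y_l)$ has a $\rho'\times\rho'$ minor of order at most $\rho'b/2$. By the Cauchy--Binet formula, the same is true of the $\rho\times m$ matrix $(A_\nu Y_l)$. Complete the $\rho'$ columns of such a minor by standard basis vectors. We obtain a $\rho\times\rho$ matrix $\Theta(z)$ whose determinant has order at most $\rho'b/2$.

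\emph{Step 2: counting zeros.} By Lemmas \ref{lem:shift} and \ref{lem:basis}, there are $\alpha_1,\dots,\alpha_\rho$ of norm at most $n/2$ such that the matrix $\mathcal{Q}(x)=(Q_\nu(x+\alpha_i))_{i,\nu}$ satisfies $(\det\mathcal{Q})^*\ne0$. For $|j|\le n/2$, Definition \ref{def:ann} shows that $\rho'$ columns of $\mathcal{Q}(j+zw)\Theta(z)$ are $O(z^b)$. So $\det\mathcal{Q}(j+zw)$ has order at least $\rho'b/2$. Since $\deg\det\mathcal{Q}\le\rho N$, Lemma \ref{lem:line} gives
\[
\frac{\rho mb}{8aB}\le\frac{\rho'b}{2}\le C\rho B^r.\qedhere
\]
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

We first combine the estimates of sections \ref{sec:arith}, \ref{sec:padic} and \ref{sec:arch}. They show that all sufficiently good approximations have a common annihilator.

\begin{proposition}\label{prop:ann}
Fix $s,a,b,B$ as in section \ref{sec:forms}, and fix
\[
\tau>C_5\sqrt{\frac{D\log s}{aB}}.
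\]
Put $\kappa=\sqrt{aBD\log s}$. For all sufficiently large $\Omega$, the set $\cY_s(\tau)$ has an annihilator with $n=\lfloor\Omega/(\kappa B)\rfloor$.
\end{proposition}

\begin{proof}
Suppose that it has none. By Lemma \ref{lem:rank}, one of the minors $\Delta$ in Lemma \ref{lem:padic} is non-zero. That lemma, together with \eqref{eq:liouville} and Lemma \ref{lem:arch}, gives
\[
X^{R-R_0}\le\|\Delta\|\le\bigl(Rs\,e^{C_1Bn\log s}X^{1-\tau}\bigr)^R.
\]
For large $\Omega$ we deduce
\[
\tau\le\frac{R_0}{R}+\frac{2C_1Bn\log s}{\log X}.
\]
We have $\kappa\ge1$ and $\kappa Bn\le\Omega\le2\kappa Bn$. So $R_0\le C\kappa(Bn)^r$ and $\log X\ge\kappa Bn(\log2)/D$. As $R=aB(Bn)^r$, we obtain
\[
\tau\le C\Bigl(\frac{\kappa}{aB}+\frac{D\log s}{\kappa}\Bigr)=2C\sqrt{\frac{D\log s}{aB}}.
\]
This is false if we take $C_5=2C$.
\end{proof}

Note that $n\to\infty$ as $\Omega\to\infty$. The thresholds for $n$ in section \ref{sec:zero} do not depend on the vectors $y$ or on the annihilator. Hence the zero estimates apply for all large $\Omega$.

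\begin{proposition}\label{prop:single}
Let $s\ge3$ and $\tau>C_6\sqrt{D\log s/s}$. Then $\cY_s(\tau)=\{0\}$ for all sufficiently large $\Omega$.
\end{proposition}

\begin{proof}
The claim is clear for $\tau>1$. So, after enlarging $C_6$, we may assume that $s$ exceeds any given constant. We may also assume $C_3\ge1$. Take $B=1$, $b=\lfloor s/2\rfloor$ and $a=\lfloor s/(4C_3)\rfloor$. If $C_6$ is large enough, Proposition \ref{prop:ann} provides an annihilator of $\cY_s(\tau)$. Since $b>C_3a$, Proposition \ref{prop:zero1} shows that $y_1=0$ for every $y\in\cY_s(\tau)$. By Lemma \ref{lem:approx}(1), $y=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}(1)]
Take $\tau=1/(2\delta_E(s))$. By Lemma \ref{lem:approx}(2), $\cY_s(\tau)\ne\{0\}$ for large $\Omega$. For $s\ge3$, Proposition \ref{prop:single} gives
\[
\delta_E(s)\ge\frac{1}{2C_6}\sqrt{\frac{s}{D\log s}}.
\]
The case $s=2$ follows from $\delta_E(2)\ge1$ after decreasing the constant.
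\end{proof}

For the second part we use many approximations at once. The point is that if $\delta_E$ is small throughout a long range, then their span contains many vectors of high order.

\begin{proof}[Proof of Theorem \ref{thmC}(2)]
We may assume $\gamma>0$. The hypothesis means that $1/\gamma+1/(r+1)>2$, and it implies $\gamma<2/3$. Choose $0<\varepsilon\le1/20$ with
\begin{equation}\label{eq:eps}
\frac1\gamma+\frac1{r+1}\ge2+7\varepsilon,
\end{equation}
and put $I=\lceil1/\varepsilon\rceil$. Let $s_1$ be large, and suppose that
\begin{equation}\label{eq:hyp}
\delta_E(u)\le u^\gamma\qquad\text{for all integers }u\in[\sqrt{s_1},s_1].
\end{equation}
Let $s$ be the largest multiple of $4^I$ not exceeding $s_1$. For $0\le i\le I$ put
\[
t_i=4^{-i}s,\qquad\tau_i=\tfrac12s^{i\varepsilon-\gamma}.
\]
Only finitely many choices of parameters can occur below, and we take $\Omega$ large enough for all of them. From the next paragraph on, implied constants are independent of $s$ and $\Omega$, except in the one application of Lemma \ref{lem:approx}(2), where the constant may depend on $s$.

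\emph{Step 1: many independent approximations.} By \eqref{eq:hyp} and Lemma \ref{lem:approx}(2) we have $\#\cY_{t_0}(\tau_0)\ge X^{D/3}$. On the other hand $\cY_{t_I}(\tau_I)=\{0\}$, as $\tau_I>1$. So for some $i<I$,
\[
\#\cY_{t_i}(\tau_i)\ge X^{D/(3I)}\,\#\cY_{t_{i+1}}(\tau_{i+1}).
\]
Write $t=t_i$ and $\tau=\tau_i$. Let $W\subset V_t$ be the span of $\cY_t(\tau)$, and let $m_1$ be the dimension of its truncation to the first $t/4$ coordinates. Lemma \ref{lem:approx}(3) gives $m_1\tau_{i+1}\ge1/(4I)$, that is,
\begin{equation}\label{eq:m1}
\tau^{-1}\le4I\,s^\varepsilon m_1.
\end{equation}
Since $\cY_t(\tau)\ne\{0\}$, Proposition \ref{prop:single} gives $\tau\le s^{-2/5}$. Hence $m_1\ge s^{1/3}$.

\emph{Step 2: vectors of high order.} Put $u=\lfloor(m_1/2)^{1/\gamma}\rfloor$. Then $u\ge\sqrt{s_1}$, because $1/\gamma>3/2$. Also $u\le t/4$, because $m_1\le\delta_E(t/4)\le(t/4)^\gamma$. By \eqref{eq:hyp}, the truncation of $W$ to the first $u$ coordinates has dimension at most $\delta_E(u)\le m_1/2$. So an echelon basis of $W$ contains $m:=\lceil m_1/2\rceil$ vectors whose first non-zero coordinates have distinct indices in $(u,t/4]$. Set
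\[
a=u-1,\qquad b=t/2.
\]
These $m$ vectors have vanishing first coordinate and distinct orders in $[a,b/2]$. Moreover $m\le a\le b$ and $a+b\le t$.

\emph{Step 3: conclusion.} Take $B=\lfloor(m/(2C_4))^{1/(r+1)}\rfloor$. Then $1\le B\le m$ and $mb>C_4aB^{r+1}$. By Proposition \ref{prop:zero2}, applied with $t$ in place of $s$, the space $W$ has no annihilator. Hence $\cY_t(\tau)$ has none. Proposition \ref{prop:ann} and \eqref{eq:m1} now give
\[
aB\le C_5^2D\,\tau^{-2}\log t\ll m_1^2\,s^{2\varepsilon}\log s.
\]
But by \eqref{eq:eps},
\[
aB\gg m_1^{1/\gamma+1/(r+1)}\ge m_1^{2+7\varepsilon}\ge m_1^2\,s^{7\varepsilon/3}.
\]
These two bounds are incompatible for large $s_1$. So \eqref{eq:hyp} fails. This proves Theorem \ref{thmC}, and with it Theorems \ref{thmA} and \ref{thmB}.
\end{proof}

\end{document}
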